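# Short Star-Products and HyperKähler Metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Beem, Peelaers and Rastelli conjectured that quantizations of hyperKähler cones admit short star-products, and that the physical one is positive. We prove the large-degree form of this prediction, to all orders, for every hyperKähler cone and every quantization, by quantizing twistor lines. The solution is unique. It is even for even quantizations and unitary for those with a conjugation. For an isolated singularity it yields operators satisfying the axioms of a unitary short star-product up to errors of norm $O(d^{-\infty})$ in degree $d$. In general the same estimate holds away from the singular locus. Conversely, a Kähler cone metric supports such a solution only if it is hyperKähler. The errors cannot be removed in general: we give a counterexample to the exact existence conjecture.

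## 1 Introduction

The purpose of this paper is to derive short star-products from the metric of a hyperKähler cone, and to recover the metric from them.

Let $X$ be a conical symplectic singularity, $A=\mathcal O(X)=\bigoplus_d A_d$, and $\mathbf A$ a filtered quantization of $A$. A star-product $a*b=\sum_k C_k(a,b)$ is *short* if $C_k(a,b)=0$ for $k>\min(\deg a,\deg b)$. Such products come from 3-dimensional $N=4$ superconformal field theory [BPR], and their algebraic theory was developed by Etingof and Stryker [ES].

Suppose $\mathbf A$ has a conjugation $\rho$. A *unitary* short star-product then amounts to an inner product on $A$ making the $A_d$ orthogonal, and operators $\mathsf L_a,\mathsf R_a$ on $A$, linear in $a\in\mathbf A$, with the following properties.

- **(a)** If $a\in F_m\mathbf A$ has parity $m$, then $\mathsf L_a,\mathsf R_a$ map $A_d$ to $A_{d+m}\oplus A_{d+m-2}\oplus\dots\oplus A_{d-m}$. The first component is multiplication by the symbol of $a$.
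- **(b)** $\mathsf L_a^\dagger=\mathsf R_{\rho(a)}$.
- **(c)** The operators $\mathsf L_a\mathsf L_b-\mathsf L_{ab}$, $\ \mathsf R_b\mathsf R_a-\mathsf R_{ab}$ and $[\mathsf L_a,\mathsf R_b]$ vanish.

Indeed, $a\mapsto\mathsf L_a1$ is the inverse of a quantization map. It equals $a\mapsto \mathsf R_a1$, since a filtered automorphism commuting with parity is determined by its associated graded [ES, Section 2.4].

It was conjectured in [BPR] that every even quantization of a hyperKähler cone has an even short star-product, and that a unitary one exists. Nondegenerate short star-products for quotient singularities and nilpotent cones were constructed in [ES]. Positivity has been studied for Kleinian singularities [EKRS, KV] and gauge theories [Ga, GHRWZ, K1, K2], and for nilpotent orbits through unipotent representations [DM]. All these results use a special presentation of $\mathbf A$. The physical reason for shortness is the non-holomorphic ${\rm SU}(2)$-symmetry of the cone, but to our knowledge no construction from this symmetry was available. The question has become more pressing since Odaka proved that every symplectic singularity carries a hyperKähler cone metric [O].

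Our first main result (Theorem 3.5) concerns *asymptotic* short star-products, in which $\mathsf L_a,\mathsf R_a$ are replaced by their complete symbols. Every quantization of a hyperKähler cone has exactly one, and a Kähler cone metric admitting one is hyperKähler. No resolution, symmetry or genericity is assumed.

Our second main result (Theorem 4.3) realizes this solution by operators. Conditions (a) and (b) hold exactly. For an isolated singularity, the operators in (c) have norm $O(d^{-\infty})$ on $A_d$. For an arbitrary cone this holds after localization to the smooth locus.

We do not prove that the errors can be removed. For general parameters they cannot, and Proposition 5.1 disproves the first conjecture of [BPR]. Exact positivity for the canonical quantization of an arbitrary cone is not settled here.

The construction quantizes the points $\zeta$ and $-\zeta$ of each twistor line, with Planck constant $\hbar\zeta$. This gives a family of algebras over $\mathbb P^1$ which is constant modulo $\hbar$, hence constant. An element of degree $m$ is a section of its twist by $\mathcal O(m)$, so it is a polynomial of degree at most $m$ in $\zeta$. This bound is shortness.

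An action of holomorphic quantizations on Kähler quantization was predicted by brane quantization [GuW, GaW]; see also [Ga]. The degeneration we use at $\zeta=0$ is a version of Connes's tangent groupoid. Separation of variables and the formal potential of Section 4.1 are due to Karabegov [Ka], and Section 4.2 follows the usual $L^2$ approach to Bergman projections, as in [BBS].

The paper is organized as follows. Section 2 contains definitions and two lemmas on star-products. Section 3 proves the first main result and Section 4 the second. Section 5 gives counterexamples.

## 2 Preliminaries

### 2.1 Quantizations

We use the terminology of [ES]. The bracket on $A$ has degree $-2$, quantizations are equivariant for the parity $s$, and an even quantization has an antiautomorphism $\sigma$ with $\operatorname{gr}\sigma=\mathrm i^d$.

Let $M$ be the smooth locus of $X$, of complex dimension $2n$, with symplectic form $\omega$. For any complex symplectic form $\sum dq_i\wedge dp_i$ our convention is $\{p_i,q_i\}=1$.

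Put $\mathbf A_m=\{a\in F_m\mathbf A: s(a)=(-1)^ma\}$. The Rees algebra $\mathcal R=\bigoplus_m\mathbf A_m$ has a central element $t=1\in\mathbf A_2$, and $\mathcal R/t=A$. We write $[a]\in A_m$ for the image of $a\in\mathbf A_m$.

Completing and localizing $\mathcal R$ gives a sheaf $\mathcal A$ on $M$. On a $\mathbb C^\times$-stable affine open set, $\mathcal A$ is $\mathcal O[[t]]$ with a homogeneous bidifferential star-product. This holds because differential cochains compute the Hochschild cohomology of a smooth algebra (see [Y]), and one may take homogeneous components throughout. Thus $\mathcal A$ extends to the analytic topology.

An element $c\in\mathbb C^\times$ acts on $\mathcal A$ by an operator $c^*$, which pulls back functions and sends $t$ to $c^2t$. In particular, $c^*a=c^ma$ for $a\in\mathbf A_m$. Locally $\mathcal A$ has *quantum Darboux coordinates* $Z_1,\dots,Z_{2n}$, satisfying $[Z_i,Z_k]=tc_{ik}$ with $c_{ik}$ constant [KS].

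### 2.2 HyperKähler cones

As in [ES, Section 2.5], a hyperKähler cone has an ${\rm SU}(2)$-action rotating its complex structures. Together with dilations, it extends the $\mathbb C^\times$-action on $M$ to an action of the nonzero quaternions. Let $r$ be the distance to the vertex, a continuous proper function on $X$, and put $\varphi=2r^2$.

The twistor line through $p\in M$ is given in two charts by
$$x_p(\zeta)=(1+\zeta j)p,\qquad \tilde x_p(\zeta)=(\zeta+j)p .$$
These maps are holomorphic in $\zeta$. They satisfy $x_p(\zeta)=\zeta\,\tilde x_p(1/\zeta)$ and $x_{cp}(\zeta c/\bar c)=c\,x_p(\zeta)$. The rotation of the Kähler forms is expressed by the standard formula [HKLR, Sw]
$$x(\zeta)^*\omega=\Omega(\zeta):=\omega+\tfrac{\zeta}{2}\,\partial\bar\partial\varphi+\zeta^2\bar\omega, \tag{2.1}$$
which also fixes the sign of $j$. The quaternionic structure on $A$ is $\rho(f)=\overline{f\circ j}$.

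### 2.3 Asymptotic short star-products

In this subsection $X$ need not be hyperKähler. Fix a conjugation $\rho(f)=\overline{f\circ j}$ of $A$, where $j$ is an antiholomorphic automorphism of $X$. Fix also a smooth strictly plurisubharmonic function $\varphi$ on $M$ with $\varphi(cp)=|c|^2\varphi(p)$.

A function has *bidegree* $(k,l)$ if $h(cp)=c^k\bar c^{\,l}h(p)$. We give $\hbar$ bidegree $(1,1)$.

Let $h\star k=\sum\hbar^\nu B_\nu(h,k)$ be a bidifferential star-product on $C^\infty(M)[[\hbar]]$ quantizing $\partial\bar\partial\varphi$. It has *separation of variables* if $h\star f=hf$ and $\bar f\star h=\bar fh$ for all local holomorphic $f$.

**Definition 2.1.** An *asymptotic short star-product* consists of such a product $\star$ and linear maps
$$L(a)=\sum_{k=0}^mL_k(a)\zeta^k,\qquad R(a)=\sum_{k=0}^mR_k(a)\zeta^k\qquad(a\in\mathbf A_m),$$
with coefficients in $C^\infty(M)[[\hbar]]$, subject to the following conditions.

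- **(S1)** $L$ is a homomorphism and $R$ an antihomomorphism of $\mathcal R$. Their images commute, and $L(t)=R(t)=\hbar\zeta$.
- **(S2)** $L_0(a)=R_0(a)=[a]$ and $L_m(a)=(-1)^mR_m(a)=[a]\circ j$.
- **(S3)** $R_k(a)\equiv(-1)^kL_k(a)$ modulo $\hbar$.
- **(S4)** The product $\star$ preserves bidegrees, and $L_k(a),R_k(a)$ have bidegree $(m-k,k)$.

It is *even* if $R_k(a)=(-1)^kL_k(a)$ whenever $\sigma(a)=\mathrm i^ma$. When $\rho$ lifts to $\mathbf A$, it is *unitary* if
$$\overline{h\star k}=\bar k\star\bar h,\qquad \overline{L_k(a)}=R_{m-k}(\rho a).$$

The series $L_k(a)$ plays the role of the symbol of $C_k(a,\cdot)\colon A_d\to A_{d+m-2k}$, and the expansion in $\hbar$ is an expansion in $1/d$. The bound $k\le m$ is the shortness condition.

**Example 2.2.** Let $X=\mathbb C^2$, $\omega=dz_1\wedge dz_2$ and $\varphi=2|z_1|^2+2|z_2|^2$. Then
$$L(z_1)=z_1-\zeta\bar z_2,\qquad L(z_2)=z_2+\zeta\bar z_1,$$
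and $R$ is obtained by changing the sign of $\zeta$. Letting $\bar z_i$ act by $\frac12\partial_{z_i}$ and setting $\zeta=1$, we recover the symmetric Moyal–Weyl product.

### 2.4 Two lemmas on star-products

Let $\mathcal C$ be the sheaf on $M\times\mathbb P^1$ of smooth functions holomorphic in $\zeta$. Differential operators on $\mathcal C$ will differentiate only along $M$ and have coefficients in $\mathcal C$.

A *quantized sheaf* is a sheaf of algebras locally identified with $\mathcal C[[\hbar]]$ equipped with a bidifferential star-product. Two identifications are required to differ by a series $1+\hbar D_1+\cdots$ of differential operators. The *symbol* of a section is its reduction modulo $\hbar$.

**Lemma 2.3.** *Let $\Lambda=\sum\hbar^k\Lambda_k$ be a local homomorphism between bidifferential star-product algebras of regular, holomorphic, antiholomorphic or smooth functions. We allow $t\mapsto\hbar\zeta$. If $\Lambda_0$ is pullback by a map, then every $\Lambda_k$ is a differential operator along this map.*

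*Proof.* By induction on $k$, the expression
$$\Lambda_k(fg)-\Lambda_0(f)\Lambda_k(g)-\Lambda_k(f)\Lambda_0(g)$$
is bidifferential, say of order at most $N$ in each argument. So the value of $\Lambda_k$ at a point annihilates the $(N+2)$-nd power of the maximal ideal of the image point, and depends only on a jet. The coefficients are found by evaluating on polynomials in local coordinates. ∎

**Lemma 2.4.** *Let $Y_1,\dots,Y_N$ be sections of a quantized sheaf $\mathcal B$, with symbols $y_i$, such that $[Y_i,Y_k]=\hbar c_{ik}(\zeta)$.*

*(i) Symmetrization of polynomials extends, by differential operators, to a map $f\mapsto f(Y)$ on holomorphic functions. It is a homomorphism for the Moyal product defined by $c_{ik}$.*

*(ii) Suppose that the $dy_i$ form a basis of $T^*M\otimes\mathbb C$. Give $\mathcal C[[\hbar]]$ the Moyal product in the dual commuting vector fields. Then there is a unique isomorphism of quantized sheaves $\mathcal C[[\hbar]]\to\mathcal B$ sending $y_i$ to $Y_i$.*

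*Proof.* Solving the differential equation for the exponential order by order gives
$$\exp_\star\Big(\sum\xi_iY_i\Big)=e^{\sum\xi_iy_i}\Big(1+\sum_{k\ge1}\hbar^kP_k(\xi)\Big),$$
where the $P_k$ are polynomials in $\xi$ with coefficients in $\mathcal C$. Put
$$f(Y)=f(y)+\sum_k\hbar^k\big(P_k(\partial)f\big)(y).$$
In case (ii) this formula makes sense for every $f\in\mathcal C$. Multiplicativity and uniqueness are identities between differential or bidifferential operators. They can therefore be checked on polynomials in $y$, where they are standard properties of the Weyl algebra. ∎

The same lemma applies to $\mathcal A$. In particular, every local section of $\mathcal A$ has the form $f(Z)$ with $f\in\mathcal O[[t]]$.

## 3 Classification of asymptotic short star-products

### 3.1 From star-products to the metric

**Proposition 3.1.** *Suppose that $(\mathbf A,\varphi,j)$ admits an asymptotic short star-product. Then the metric with Kähler form $\frac{\mathrm i}{4}\partial\bar\partial\varphi$ is hyperKähler, with holomorphic symplectic form $\omega$. Moreover, $L$ modulo $\hbar$ is determined by $\varphi$. On a hyperKähler cone it equals $[a]\circ x(\zeta)$.*

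*Proof.* Modulo $\hbar$, the map $L$ is a ring homomorphism $a\mapsto\ell_a(\zeta)$ from $A$ to $C^\infty(M)[\zeta]$. So $\ell_a(\zeta)=a\circ y(\zeta)$ for a family of curves $y_p\colon\mathbb C\to X$. By (S2), $y_p(0)=p$, and $\zeta^{-1}y_p(\zeta)\to jp$ as $\zeta\to\infty$.

Conditions (S1) and (S3) give
$$\{\ell_a(\zeta),\ell_b(\zeta)\}=\zeta\,\ell_{\{a,b\}}(\zeta),\qquad \{\ell_a(\zeta),\ell_b(-\zeta)\}=0 .$$
For small $\zeta\neq0$, pull back Darboux coordinates by $y(\zeta)$ and $y(-\zeta)$. The resulting $4n$ functions have constant nondegenerate brackets. Hence
$$y(\zeta)^*\omega-y(-\zeta)^*\omega=\zeta\,\partial\bar\partial\varphi . \tag{3.1}$$

We claim that $y(\zeta)^*\omega$ is quadratic in $\zeta$. Choose a resolution $\widetilde X\to X$ obtained by blowing up a homogeneous ideal $(g_1,\dots,g_N)$ supported on the singular locus. Since $X$ has symplectic singularities, $\omega$ extends to $\widetilde X$.

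On a dense open subset $M'\subset M$, the greatest common divisor of the polynomials $\ell_{g_i}(\zeta)$ has locally constant degree. It can then be chosen to depend smoothly on the point. Dividing by it lifts $y$ to a smooth map $M'\times\mathbb C\to\widetilde X$, holomorphic in $\zeta$.

Thus $y(\zeta)^*\omega$ is entire in $\zeta$ on $M'$. At infinity it is $\zeta^2(\bar\omega+O(1/\zeta))$, because $j^*\omega=\bar\omega$. This proves the claim. By (3.1) and continuity, $y(\zeta)^*\omega=\Omega(\zeta)$ near $\zeta=0$ on all of $M$.

In particular, $\Omega(\zeta)$ has rank $2n$. Choose a frame of $T^{1,0}M$ in which $\frac12\partial\bar\partial\varphi$ is the identity matrix, and let $E$ be the matrix of $\omega$. Then $\Omega(\zeta)$ has matrix
$$\begin{pmatrix}E&\zeta\\-\zeta&\zeta^2\bar E\end{pmatrix},$$
so the rank condition says that $\bar EE=-1$. This is the quaternion relation between the Kähler form, $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$. These three forms are closed, so the metric is hyperKähler [H, Lemma 6.8].

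Finally, $\ell_a(\zeta)$ is annihilated by $\ker\Omega(\zeta)$, which equals $T^{0,1}M$ at $\zeta=0$. Suppose two families with this property first differ in the coefficient of $\zeta^k$, where $k\geq1$. The difference is holomorphic and has bidegree $(m-k,k)$, so it is zero. By (2.1), this applies to the family $a\circ x(\zeta)$. ∎

### 3.2 Quantization along twistor lines

From now on $X$ is a hyperKähler cone. Let $z,w\colon M\times\mathbb C\to M$ be either of the pairs
$$\big(x(\zeta),x(-\zeta)\big),\qquad \big(\tilde x(\zeta),\tilde x(-\zeta)\big).$$
In both cases (2.1) gives
$$z=w\ \text{ at }\zeta=0,\qquad z^*\omega-w^*\omega=\zeta\,\partial\bar\partial\varphi . \tag{3.2}$$

**Definition 3.2.** A *frame* on an open subset of $M\times\mathbb C$ is a quantized sheaf $\mathcal B$ together with homomorphisms
$$L\colon z^{-1}\mathcal A\to\mathcal B,\qquad R\colon w^{-1}\mathcal A^{\rm op}\to\mathcal B .$$
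They must be given by differential operators, have commuting images and send $t$ to $\hbar\zeta$. Their symbols must be the pullbacks by $z$ and $w$, and we require $L(f)=R(f)$ at $\zeta=0$.

**Lemma 3.3.** *Frames exist locally and are unique up to a unique isomorphism. Hence there is a frame on all of $M\times\mathbb C$.*

*Proof.* First consider a point with $\zeta\ne0$. Choose quantum Darboux coordinates $Z$ near its image under $z$, and $W$ near its image under $w$. In any frame, the sections $L(Z_i),R(W_i)$ have commutators of the form required in Lemma 2.4. By (3.2), the differentials of their symbols form a basis.

So Lemma 2.4 identifies $\mathcal B$ with a Moyal algebra. It also determines $L$ and $R$, because the identities
$$L(f(Z))=f(L(Z)),\qquad R(f(W))=f(R(W))$$
hold for polynomials, and both sides are differential in $f$. Conversely, these formulas define a frame on that Moyal algebra.

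Near a point with $\zeta=0$, take $W=Z$ and use instead
$$U_i=\tfrac12\big(L(Z_i)+R(Z_i)\big),\qquad V_i=\zeta^{-1}\big(L(Z_i)-R(Z_i)\big).$$
The last condition in Definition 3.2 makes $V_i$ regular. We have
$$[U_i,U_k]=[V_i,V_k]=0,\qquad [V_i,U_k]=\hbar c_{ik}. \tag{3.3}$$
By (3.2), the symbols $u,v$ are Darboux coordinates for $\partial\bar\partial\varphi$ when $\zeta\neq 0$. By continuity this remains true at $\zeta=0$.

Thus $\mathcal B$ is again a Moyal algebra, in which
$$L(f(Z))=f(u+\zeta v/2),\qquad R(f(Z))=f(u-\zeta v/2). \tag{3.4}$$
Conversely, (3.4) defines a frame. In both cases an isomorphism of frames is prescribed on the coordinates, so it is unique. ∎

Let $(\mathcal B,L,R)$ be the frame for $x$. Let $(\widetilde{\mathcal B},\widetilde L,\widetilde R)$ be the frame for $\tilde x$, with parameter $1/\zeta$. Over $0<|\zeta|<\infty$, the maps
$$f\mapsto\widetilde L(\zeta^*f),\qquad f\mapsto\widetilde R((-\zeta)^*f)$$
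make $\widetilde{\mathcal B}$ a frame for $x$. Indeed, $x(\pm\zeta)=\pm\zeta\,\tilde x(\pm1/\zeta)$, and $t$ is sent to $\zeta^2\cdot\hbar/\zeta=\hbar\zeta$.

By Lemma 3.3 the two sheaves glue to a quantized sheaf on $M\times\mathbb P^1$, which we again call $\mathcal B$. For $a\in\mathbf A_m$ we have
$$L(a)=\zeta^m\widetilde L(a),\qquad R(a)=(-\zeta)^m\widetilde R(a). \tag{3.5}$$

### 3.3 Descent to the cone

**Proposition 3.4.** *There is a unique triple $(\star,L,R)$, with $\star$ having separation of variables, which satisfies (S1), (S2) and*
$$L(a)\equiv[a]\circ x(\zeta),\qquad R(a)\equiv[a]\circ x(-\zeta)\pmod\hbar .$$

*Proof.* **Step 1: global sections.** Let $N\subset M$ be open and $m\ge0$. The Dolbeault complex of $\mathbb P^1$, with smooth parameters in $N$, gives
$$H^0\big(N\times\mathbb P^1,\mathcal C(m\infty)\big)=\bigoplus_{k=0}^mC^\infty(N)\zeta^k,\qquad H^1\big(N\times\mathbb P^1,\mathcal C(m\infty)\big)=0 .$$
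Put $\mathcal S(N)=\mathcal B(N\times\mathbb P^1)$. The vanishing of $H^1$ lets us lift sections through successive powers of $\hbar$. Therefore $\mathcal S$ is a complete flat deformation of $C^\infty_M$, and restriction to any value of $\zeta$ is an isomorphism. Likewise,
$$H^0\big(N\times\mathbb P^1,\mathcal B(m\infty)\big)=\bigoplus_{k=0}^m\mathcal S(N)\zeta^k .$$
By (3.5), $L(a)$ and $R(a)$ are polynomials of degree at most $m$ with coefficients in $\mathcal S(M)$.

**Step 2: separation of variables.** At $\zeta=0$ the map $L$ kills $t$. So it gives a homomorphism $\iota_0$ from holomorphic functions to $\mathcal S$. At $\zeta=\infty$ the map $\widetilde L$ gives a homomorphism $\iota_\infty$ from antiholomorphic functions to $\mathcal S$, because $\tilde x(0)=j$. Both have the identity as symbol, and both are differential by Lemma 2.3.

In a local trivialization, $\iota_\infty(\bar g)\iota_0(f)$ is a series of bidifferential operators in $\bar g$ and $f$. Hence there is a unique series $\Psi=1+\hbar\Psi_1+\cdots$ of differential operators with
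$$\Psi(\bar gf)=\iota_\infty(\bar g)\iota_0(f).$$
By uniqueness, $\Psi$ is a global isomorphism $C^\infty_M[[\hbar]]\to\mathcal S$. Use it to transport the product of $\mathcal S$.

The resulting product $\star$ has separation of variables. This is immediate on functions of the form $\bar gf$, and these span all jets. Condition (S1) holds by construction. Condition (S2) follows by evaluating at $\zeta=0$ and, using (3.5), at $\zeta=\infty$.

**Step 3: uniqueness.** Let $(\star',L',R')$ be another triple. The maps $L',R'$ extend to completed localizations of $\mathcal R$, since a section with invertible symbol is invertible. By Lemma 2.3 the extensions are differential, so they extend to analytic sections of $\mathcal A$.

Thus the constant family $(\mathcal C[[\hbar]],\star')$ is a frame for $x$. By (S2), the maps $\zeta^{-m}L'$ and $(-\zeta)^{-m}R'$ make it a frame for $\tilde x$ as well. Lemma 3.3 identifies it with $\mathcal B$ over all of $\mathbb P^1$.

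Taking global sections, we obtain an equivalence from $\star$ to $\star'$ carrying $L,R$ to $L',R'$. By (S2) it fixes $A$ and its complex conjugate pointwise. Hence it fixes all products $\bar gf$ with $f,g\in A$. Being differential, it is the identity. ∎

We can now state the first main result.

**Theorem 3.5.** *(i) Every quantization $\mathbf A$ of a hyperKähler cone admits a unique asymptotic short star-product. It is even if $\mathbf A$ is even, and unitary if $\rho$ lifts to $\mathbf A$.*

*(ii) Conversely, let $X$ be a conical symplectic singularity with $\varphi,j$ as in Section 2.3. If some quantization admits an asymptotic short star-product, then the metric defined by $\varphi$ is hyperKähler.*

*Proof.* Part (ii) is Proposition 3.1. Uniqueness in (i) follows from Propositions 3.1 and 3.4.

The triple of Proposition 3.4 satisfies (S1)–(S3). For $c\in\mathbb C^\times$, make the substitution
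$$(p,\hbar,\zeta)\mapsto(cp,\ |c|^2\hbar,\ \zeta c/\bar c)$$
and multiply $L(a),R(a)$ by $c^{-m}$. The conditions of Proposition 3.4 are preserved, so the triple is unchanged. This is (S4).

If $\mathbf A$ is even, put
$$L'_k(a)=(-1)^k\mathrm i^{-m}R_k(\sigma a),\qquad R'_k(a)=(-1)^k\mathrm i^{-m}L_k(\sigma a).$$
Then $(\star,L',R')$ satisfies (S1)–(S4). Uniqueness gives evenness.

If $\rho$ lifts to $\mathbf A$, put
$$h\star'k=\overline{\bar k\star\bar h},\qquad L'_k(a)=\overline{R_{m-k}(\rho a)},\qquad R'_k(a)=\overline{L_{m-k}(\rho^{-1}a)} .$$
This triple also satisfies (S1)–(S4). For (S2) and (S3) one uses $\rho(f)=\overline{f\circ j}$ and $\rho^2=s$ on $A$. Uniqueness gives unitarity. ∎

## 4 Realization by operators

In this section we assume that $\rho$ lifts to $\mathbf A$, so that the asymptotic short star-product is unitary.

### 4.1 The weight

**Lemma 4.1.** *There is a real formal series $\widehat\Phi=\sum_\nu\hbar^\nu\Phi_\nu$ on $M$ such that, in holomorphic Darboux coordinates,*
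$$(\bar\partial_i\widehat\Phi)\star h=(\bar\partial_i\widehat\Phi)\,h-\hbar\,\bar\partial_ih . \tag{4.1}$$
*Here $\Phi_0=\varphi$, the function $\Phi_\nu$ has bidegree $(1-\nu,1-\nu)$ for $\nu\ne1$, and $\Phi_1$ is a constant multiple of $\log\varphi$ plus a $\mathbb C^\times$-invariant function. Moreover, $B_\nu(h,k)$ involves only holomorphic derivatives of $h$, of order at most $\nu$.*

*Proof.* For a local section $f$ of $\mathcal A$, let $V(f)$ be the value of $\zeta^{-1}(L(f)-R(f))$ at $\zeta=0$. It depends only on $f$ modulo $t$. By (3.4),
$$V(f)=\sum_i V_i\star\partial_if=\sum_i V_i\,\partial_if .$$
There is no ordering correction, because $\sum c_{ik}\partial_i\partial_kf=0$. So $V$ is a derivation, and $V(f)=\theta(\{f,\cdot\})$ for a globally defined formal $(1,0)$-form $\theta$. By (S4), $\theta$ has bidegree $(1,1)$.

Put $\theta_i=\theta(\partial_i)$. By (3.3), the $\theta_i$ commute under $\star$, and $[\theta_i,f]_\star=\hbar\partial_if$ for holomorphic $f$. Testing on $h=\bar gf$, and then conjugating, gives
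$$h\star\theta_i=h\theta_i-\hbar\,\partial_ih,\qquad \bar\theta_i\star h=\bar\theta_ih-\hbar\,\bar\partial_ih .$$
Commutativity of the $\theta_i$ now gives $\partial_i\theta_k=\partial_k\theta_i$. Computing $\bar\theta_k\star\theta_i$ in both ways gives $\bar\partial_k\theta_i=\partial_i\bar\theta_k$. Thus the real form $\theta+\bar\theta$ is closed.

The algebraic fundamental group of $M$ is finite [N], so $H^1(M,\mathbb R)=0$. Hence $\theta+\bar\theta=d\widehat\Phi$, which proves (4.1). The homogeneity of the $\Phi_\nu$ follows from that of $\theta$. The commutator with holomorphic functions shows that $\partial(\Phi_0-\varphi)$ is holomorphic. It has bidegree $(1,1)$, so it vanishes, and $\Phi_0=\varphi$.

Finally, the operator $h\mapsto h\star k$ commutes with multiplication by antiholomorphic functions, so it contains only holomorphic derivatives. It also commutes with the operator (4.1). By induction on $\nu$, the commutators $[B_\nu(\cdot,k),\bar\partial_i\varphi]$ have order at most $\nu-1$. Since $\partial\bar\partial\varphi$ is nondegenerate, $B_\nu(\cdot,k)$ has order at most $\nu$. ∎

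### 4.2 Toeplitz operators

Fix a $\mathbb C^\times$-invariant function $\chi\in C^\infty(M)$ whose support is compact modulo $\mathbb C^\times$. If the singularity is isolated, we may take $\chi=1$.

Set $\hbar=1$. By Borel's lemma, choose a real ${\rm U}(1)$-invariant function $\Phi$ which is asymptotic to $\sum\Phi_\nu$, with all derivatives, on a conic neighborhood of $\operatorname{supp}\chi$. Cut off the correction $\Phi-\varphi$ outside a slightly larger cone and inside a large ball. This arranges that
$$\Phi-\varphi=O(\log(2+\varphi)),\qquad \mathrm i\,\partial\bar\partial\Phi\ge\tfrac{\mathrm i}{2}\,\partial\bar\partial\varphi .$$

Let $d\mu=e^{-\Phi}|\omega^n|^2$. The form $\omega^n$ extends to a resolution, so $A\subset L^2(\mu)$. The spaces $A_d$ are orthogonal. By normality and Fourier decomposition, their sum is dense in the space of holomorphic $L^2$ functions.

Let $\Pi$ be the orthogonal projection onto that space, and put $T_h\psi=\Pi(h\psi)$. We will use two estimates.

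First, $M$ is quasi-projective, so it has a complete Kähler metric. The Hörmander–Demailly theorem [D, Théorème 4.1], applied to the top forms $u\,\omega^n$, gives
$$\|u-\Pi u\|\le C\|\bar\partial u\| . \tag{4.2}$$
Here $\bar\partial u$ is measured in the cone metric.

Second, radial integration gives, for $\psi\in A_d$ with $d\geq 1$ and for $N\in\mathbb R$,
$$\|(1+r)^N\psi\|\le C_N\,d^{N/2+C}\|\psi\|, \tag{4.3}$$
where $C$ does not depend on $N$.

Call a smooth function *admissible* if it has finitely many ${\rm U}(1)$-weights, has polynomial growth, and has a termwise differentiable expansion in homogeneous functions on $\operatorname{supp}\chi$. Call it *localized* if it is also supported in $\operatorname{supp}\chi\cap\{r\ge1\}$.

Write $P\equiv Q$ if $\|(P-Q)|_{A_d}\|=O(d^{-\infty})$. By (4.3), $T_h$ has polynomially growing norm for admissible $h$. If $h$ is localized and has zero expansion, then $T_h\equiv0$.

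**Lemma 4.2.** *Let $h$ be admissible and $k$ localized. Then $T_hT_k\equiv T_{h\star k}$, where $h\star k$ denotes any localized function with expansion $\sum_\nu B_\nu(h,k)$.*

*Proof.* Suppose that $k$ has order $m$, meaning that its $l$-th derivatives are $O(r^{m-l})$. Put $P_N=\sum_{\nu\le N}B_\nu(\cdot,k)$. Let $K_N$ be its transpose with respect to $\mu$.

The operator $P_N$ involves only holomorphic derivatives. So for $\psi,\psi'\in A$ we have
$$\int(P_Nh)\,\psi\,\overline{\psi'}\,d\mu=\int h\,(K_N\psi)\,\overline{\psi'}\,d\mu . \tag{4.4}$$
Taking $h=1$ gives $\Pi K_N\psi=T_k\psi$. It remains to show that $K_N\psi$ is nearly holomorphic.

In Darboux coordinates, the transpose of $\bar\partial_i$ is $D_i=\bar\partial_i\Phi-\bar\partial_i$. Since $\bar\partial\psi=0$, the function $\bar\partial_iK_N\psi$ is obtained by applying the transpose of $[P_N,D_i]$ to $\psi$.

By (4.1) and associativity, the untruncated formal commutator vanishes. So all terms of $[P_N,D_i]$ of formal order at most $N$ in $\hbar$ cancel. By Lemma 4.1, what remains has order at most $N$ and contains only holomorphic derivatives. By homogeneity, a term of formal order $e$ containing $l$ derivatives has a coefficient of size $O(r^{m+1-2e+l})$. Hence the remaining coefficients, and their derivatives, are $O(r^{m-N})$.

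The transpose is built from these coefficients and the operators $e^{\Phi}\partial_ie^{-\Phi}$. Along $\operatorname{supp}k$ the metric has bounded geometry, and the derivatives of $\Phi$ of order at least two are bounded. So on balls of a fixed small radius, $\Phi$ is the real part of a holomorphic function plus a function bounded with all derivatives.

Cauchy's estimates now bound each iterate of the operators $e^{\Phi}\partial_ie^{-\Phi}$ on $\psi$ by the weighted $L^2$ norm of $\psi$ on a slightly larger ball. Summing over balls gives
$$\|\bar\partial K_N\psi\|\le C_N\|(1+r)^{m-N}\psi\| .$$

By (4.2) and (4.3), for $\psi\in A_d$,
$$\|K_N\psi-T_k\psi\|=O(d^{C-N/2})\,\|\psi\|,$$
with $C$ independent of $N$. Substitute this in (4.4). Only $\psi'$ of degree within a bounded distance of $d$ contribute, so (4.3) gives
$$\|(T_hT_k-T_{P_Nh})|_{A_d}\|=O(d^{C-N/2}),$$
after enlarging $C$. Since $N$ is arbitrary, the lemma follows. ∎

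### 4.3 The operators

We now obtain the second main result.

**Theorem 4.3.** *Let $X$ be a hyperKähler cone and $\mathbf A$ a quantization to which $\rho$ lifts. For every $\chi$ as above, there are an inner product on $A$ and operators $\mathsf L_a,\mathsf R_a$ satisfying conditions (a) and (b) of the introduction, such that*
$$\|\mathsf E\,T_\chi|_{A_d}\|=O(d^{-\infty})$$
*for each of the three operators $\mathsf E$ in (c). If $X$ has an isolated singularity, one can take $T_\chi=1$.*

*Proof.* Use the inner product of $L^2(\mu)$. Choose a basis of $\mathbf A$, containing $1$, compatible with filtration and parity.

For a basis element $a$ of degree $m$, put $h_0(a)=[a]$ and $h_m(a)=[a]\circ j$. For $0<k<m$, choose an admissible function $h_k(a)$ of weight $m-2k$ whose expansion on $\operatorname{supp}\chi$ is $L_k(a)$. Define
$$\mathsf L_a=\sum_{k=0}^mT_{h_k(a)},$$
extend linearly, and put $\mathsf R_a=\mathsf L_{\rho^{-1}(a)}^\dagger$.

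Condition (b) holds by definition. Condition (a) follows from the weights of the $h_k(a)$ and the choice of $h_0$ and $h_m$. By unitarity in Theorem 3.5, $\mathsf R_a$ is the Toeplitz operator of an admissible function with expansion $\sum_kR_k(a)$.

Let $k$ be $\chi$ cut off near the vertex, so that $k$ is localized and $T_\chi\equiv T_k$. Apply Lemma 4.2 and (S1), with $\hbar=\zeta=1$:
$$\mathsf L_a\mathsf L_bT_k\equiv T_{L(a)\star L(b)\star k}\equiv\mathsf L_{ab}T_k .$$
The other two relations follow in the same way. ∎

**Remark 4.4.** The leading symbol of the component $\mathsf L_a\colon A_d\to A_{d+m-2k}$ is the coefficient of $\zeta^k$ in $[a]\circ x(\zeta)$. Up to normalization, it is the $k$-th descendant of the highest weight vector $[a]$ under the non-holomorphic ${\rm SU}(2)$. Shortness thus reflects the fact that $[a]$ generates a representation of dimension $m+1$.

## 5 Counterexamples to the exact statement

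The error in Theorem 4.3 is unavoidable already for the quadratic cone. There, positivity for the invariant short star-product holds only for negative values of the Casimir [ES, Section 3.9], whereas Theorem 4.3 applies to all real values. We now show that even shortness alone may fail.

**Proposition 5.1.** *Let $X$ be the nilpotent cone of a simple Lie algebra $\mathfrak g$, and let $\mathbf A$ be the quotient of ${\rm U}(\mathfrak g)$ by a self-dual central character. Suppose that the quadratic Casimir acts by zero, but the character is not that of the trivial representation. Then the even quantization $\mathbf A$ admits no even short star-product.*

*Proof.* Suppose one exists, and let $T$ be the constant term. All degrees are even, so evenness and shortness make $T$ a trace on $\mathbf A$. Thus $T$ vanishes on $\mathfrak g=[\mathfrak g,\mathfrak g]$, and the quantization map sends $A_2$ onto $\mathfrak g$.

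The form $T(xy)$ on $\mathfrak g$ is invariant, hence proportional to the Killing form. It is zero because the Casimir vanishes. By shortness, $\mathfrak g$ is also orthogonal to the image of every $A_d$ with $d\ne2$. Hence $T(\mathfrak g\mathbf A)=0$.

But $\mathfrak g\mathbf A=\mathbf A$, since the trivial representation does not factor through $\mathbf A$. This contradicts $T(1)=1$. ∎

**Example 5.2.** Let $\mathfrak g=\mathfrak{sl}_4$, so that $X$ is a Higgs branch. Take the infinitesimal character $(\alpha,\beta,-\beta,-\alpha)$ with $\alpha^2+\beta^2=5/2$, where $(\alpha,\beta)$ is not a signed permutation of $(3/2,1/2)$. Proposition 5.1 applies, so the existence conjecture of [BPR] is false. These quantizations still have even asymptotic short star-products by Theorem 3.5.

**Remark 5.3.** The hyperKähler hypothesis is also needed in [ES, Conjecture 4.1]. Grade the singularity $xy=z^3$ by $\deg x=\deg z=2$ and $\deg y=4$, so that $s=1$. In any quantization, choose a lift $\hat z$ of $z$ and a lift $\hat x$ of $x$ which is an eigenvector of $\operatorname{ad}\hat z$. Then $\hat x$, $\hat x\hat z$ and $\hat x^2$ are eigenvectors with nonzero eigenvalues, so every trace kills them. Hence $\hat x$ is orthogonal to $F_2\mathbf A$, and no trace is nondegenerate.
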